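\documentclass[leqno,final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\veps}{\varepsilon}
\newcommand{\nab}{\nabla}

\begin{document}

\title{A multi-modes construction of extended states for slowly decaying random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the zero energy equation for the operator $-\Delta+v\eta+W$ on $\Z^d$, $d\ge5$, where $\eta$ is a centered i.i.d.\ field, $v$ is a decaying envelope and $W=O(v^2)$ is a deterministic counterterm. For $v=\veps|x|^{-\alpha}$, Bourgain constructed solutions uniformly close to $1$ when $\alpha>1/3$, and conjectured that this is possible for every $\alpha>0$. The best previous range was $\alpha>1/4$. We prove the conjecture. We first build a multi-modes representation, to all orders, in which every mode solves the same Poisson equation with a recursively defined random source. A finite modes approximation and a stability estimate then give the extended state, with a counterterm that is a polynomial in $v$. Sharp two-sided bounds for the Green's function follow. Finally, for bounded $\eta$ we extend the existence result to envelopes of size $\veps(\log|x|)^{-2/d}$. We show that for slower decay no deterministic counterterm yields a solution bounded between two positive constants.
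\end{abstract}

\section{Introduction}\label{sec-1}

Schr\"odinger operators with decaying random potentials interpolate between scattering theory and the Anderson model. They are used to measure how much disorder a delocalized wave can withstand. In one dimension the answer is known: for a potential of size $|x|^{-\alpha}$, the spectrum inside the band is absolutely continuous if $\alpha>1/2$ and pure point if $\alpha<1/2$. We refer to \cite{KLS} for this theory and to \cite{Bou02} for the range $\alpha>1/2$ in two dimensions. In high dimensions, extended states are expected to survive much slower decay.

We consider this question at the bottom of the spectrum, in the form posed by Bourgain \cite{Bou03}. Let $\{\eta(x)\}_{x\in\Z^d}$ be real, centered, independent and identically distributed (i.i.d.) random variables. Given an envelope $v:\Z^d\to\R$, we seek a \emph{deterministic} function $W=O(v^2)$ such that, with probability close to one, the problem
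\begin{alignat}{2}
H\zeta:=-\Delta\zeta+(v\eta+W)\zeta&=0 &&\qquad\mbox{in }\Z^d,\label{eq1.1}\\
|\zeta-1|&\le C\sqrt\veps &&\qquad\mbox{in }\Z^d\label{eq1.2}
\end{alignat}
has a solution. Here $\veps$ is the size of $v$. Such a $\zeta$ is called a proper extended state. The model case is
\begin{equation}\label{eq1.3}
d\ge5,\qquad \eta(x)=\pm1,\qquad v(x)=\veps|x|^{-\alpha},\qquad |x|:=\max\{1,|x_1|,\dots,|x_d|\}.
\end{equation}
The counterterm $W$ compensates for the local shift of the spectral edge caused by the disorder.

The natural approach is to expand the resolvent in a Born series and to cancel its non-random terms by the choice of $W$, as in the work of Spencer and of Elgart on Lifshitz tails (cf.\ \cite{Elg}). Bourgain \cite{Bou03} carried this out to fourth order and solved \eqref{eq1.1}--\eqref{eq1.3} for $\alpha>1/3$. He conjectured that further renormalizations give the same result for every $\alpha>0$. He later outlined a proof of a different statement, the absence of dynamical localization, for all $\alpha>0$ \cite{Bou08}; see the account in \cite{LSZ}. Liu, Shi and Zhang \cite{LSZ} reached sixth order and solved the problem for $\alpha>1/4$. They also bounded the Green's function by $C|x-y|^{2-d+\delta}$ with a small loss $\delta>0$. To our knowledge this is the best available result. The difficulty is that new non-local deterministic terms appear as the order grows, each needing its own cancellation. One such term is identified in \cite{LSZ} as an obstacle to treating $\alpha\le1/6$ by that scheme.

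In this paper we prove the conjecture and determine the slowest admissible decay. For every $\alpha>0$ we solve \eqref{eq1.1}--\eqref{eq1.3} with
\[
W=c_2v^2+\dots+c_Nv^N,\qquad (N+1)\alpha>2,
\]
where the constants $c_n$ depend only on $d$ and the law of $\eta$. Any centered law with finite moments is allowed, and the Green's function of $H$ is comparable to $|x-y|^{2-d}$ (Theorem \ref{thm4.2}). For bounded $\eta$, and with an implicitly defined counterterm, the same conclusions hold whenever $|v(x)|\le\veps(\log(e|x|))^{-2/d}$ (Theorem \ref{thm5.5}). This rate cannot be improved (Theorem \ref{thm6.2}). All these results concern zero energy, and we make no claim about the spectral type inside the band.

Our starting point is the multi-modes method of Feng, Lin and Lorton \cite{FLL} for the random Helmholtz equation. They expand the \emph{solution} in powers of the disorder strength, so that all modes solve one deterministic equation with sources supplied by earlier modes. They estimate the modes by induction and control the truncation error by a stability estimate. We follow the same plan. A direct induction fails here because $(-\Delta)^{-1}$ is unbounded. We therefore run the induction on the \emph{relative} change of the solution when one value of $\eta$ is resampled. This quantity solves an equation in divergence form, whose modes are generated by the bounded operator $\nab(-\Delta)^{-1}\nab^*$. No term of the Born series has to be examined individually.

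Several other ingredients are borrowed. The ground state transform is classical. Bounding a stationary field by its sensitivity to resampling goes back to Naddaf and Spencer and to Gloria and Otto (cf.\ \cite{GO}). Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT} combined that idea, order by order, with counterterms fixed by a mean zero condition. Singular integral bounds for a perturbation series in divergence form appear in \cite{Bou18}. Freezing a slowly varying parameter is the usual two-scale ansatz of homogenization \cite{BLP}. The optimality proof rests on Lifshitz's rare region argument.

Section \ref{sec-2} collects the deterministic estimates. Section \ref{sec-3} constructs the modes and analyzes the residual of their finite sums. The conjecture is proved in Section \ref{sec-4}. Logarithmic envelopes are treated in Section \ref{sec-5}, and the optimality of the rate is shown in Section \ref{sec-6}.

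\section{Analysis of the lattice equation}\label{sec-2}

\subsection{Preliminaries}\label{sec-2.1}
Let $d\ge3$. We keep the convention $|x|\ge1$ of \eqref{eq1.3} for lattice points, and we write $y\sim x$ for nearest neighbors. Set
\[
\nab_if(x)=f(x+e_i)-f(x),\quad \nab_i^*f(x)=f(x-e_i)-f(x),\quad \nab^*F=\sum_i\nab_i^*F_i,
\]
so that $-\Delta=\nab^*\nab$. The norm of $\ell^t(\Z^d)$ is $\norm{\cdot}_t$. For a random field, $\norm{f}_{t,p}$ is the $\ell^t$ norm of $x\mapsto\norm{f(x)}_{L^p}$. For $1<t<d$ we define $t^*$ by $1/t^*=1/t-1/d$. The letters $C$ and $c$ stand for positive constants that never depend on $\veps$.

Two algebraic identities are used repeatedly. The first is the product rule
\begin{equation}\label{eq2.1}
\xi\,\nab^*F=\nab^*(\xi F)-\sum_jF_j(\cdot-e_j)\,\nab_j^*\xi .
\end{equation}
The second is the ground state transform. Given $u$, put $a_i(x)=u(x)u(x+e_i)$ and $a\nab\psi=(a_i\nab_i\psi)_i$. Then $\nab^*a\nab\psi(x)=\sum_{y\sim x}u(x)u(y)(\psi(x)-\psi(y))$. Hence, for any potential $Q$,
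\begin{equation}\label{eq2.2}
u\,(-\Delta+Q)(u\psi)=\nab^*a\nab\psi+\psi\,u\,(-\Delta+Q)u .
\end{equation}

Let $G$ be the Green's function of $-\Delta$. It satisfies $|\nab^jG(x)|\le C|x|^{2-d-j}$ for $0\le j\le3$ (cf.\ \cite{Uch}). With $I(x):=|x|^{1-d}$, the discrete Hardy--Littlewood--Sobolev inequality (cf.\ \cite{SW}) reads
\begin{equation}\label{eq2.3}
\norm{I*f}_{t^*}\le C\norm{f}_t,\qquad 1<t<d.
\end{equation}
For a vector field $F$ let $\cT F:=\sum_i(\nab_i^*G)*F_i$. Then, for $1<t<d$ and $1<p<\infty$,
\begin{equation}\label{eq2.4}
-\Delta\cT F=\nab^*F,\qquad \norm{\cT F}_{t^*,p}+\norm{\nab\cT F}_{t,p}\le C_{t,p}\norm{F}_{t,p}.
\end{equation}
The bound on $\cT F$ follows from \eqref{eq2.3} and Minkowski's inequality. The operator $\nab\cT$ has a bounded symbol and a Calder\'on--Zygmund kernel. It is thus bounded on $\ell^p$, on $\ell^p(L^p)$ by Fubini's theorem, and on $\ell^t(L^p)$ by the vector-valued Calder\'on--Zygmund theorem \cite{BCP}.

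We also use the following consequence of the Gaussian heat kernel bounds of \cite{Del}. If $1/4\le a_i\le4$, then the Green's function $G_a$ of $\nab^*a\nab$ satisfies
\begin{equation}\label{eq2.5}
c|x-y|^{2-d}\le G_a(x,y)\le C|x-y|^{2-d},
\end{equation}
with constants depending only on $d$. By the maximum principle, the Dirichlet Green's function of any finite set lies between $0$ and $G_a$.

\subsection{Green's function and stability estimates}\label{sec-2.2}
We first note that an extended state controls the Green's function.

\begin{lemma}\label{lem2.1}
Let $H=-\Delta+Q$, and suppose that $H\zeta=0$ in $\Z^d$ with $|\zeta-1|\le1/2$. Then $H$ is bounded and nonnegative, and $G_H(x,y):=\lim_{\mu\downarrow0}(H+\mu)^{-1}(x,y)$ satisfies
\begin{equation}\label{eq2.6}
c|x-y|^{2-d}\le G_H(x,y)\le C|x-y|^{2-d}\qquad\forall x,y\in\Z^d .
\end{equation}
\end{lemma}

\begin{proof}
The potential $Q=\Delta\zeta/\zeta$ is bounded. By \eqref{eq2.2} with $u=\zeta$, we have $\zeta(H+\mu)\zeta=\nab^*a\nab+\mu\zeta^2$, so $H\ge0$. By the maximum principle, the kernel of $(\nab^*a\nab+\mu\zeta^2)^{-1}$ lies between the kernels obtained on replacing $\zeta^2$ by $9/4$ and by $1/4$. Both tend to $G_a$. Thus $G_H(x,y)=\zeta(x)G_a(x,y)\zeta(y)$, and \eqref{eq2.5} applies.
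\end{proof}

The next result turns an approximate solution into an exact one. Fix $q\in(2,d)$ and define
\[
\norm{w}_*:=\norm{I*|w|}_q .
\]
Clearly $\norm{w}_q\le\norm{w}_*$. By \eqref{eq2.3}, H\"older's inequality and $\ell^q\subset\ell^d$,
\begin{equation}\label{eq2.7}
\norm{fg}_*\le C\norm{f}_d\norm{g}_q\le C\norm{f}_q\norm{g}_q .
\end{equation}

\begin{theorem}\label{thm2.2}
There is $\delta_0=\delta_0(d,q)>0$ with the following property. Suppose that
\[
U(-\Delta+Q)U=\nab^*b+w,\qquad \delta:=\norm{U-1}_\infty+\norm{b}_q+\norm{w}_*\le\delta_0 .
\]
Then there is $\rho$ with $\norm{\rho}_{q^*}\le C\delta$ such that $\zeta=U(1+\rho)$ solves $(-\Delta+Q)\zeta=0$.
\end{theorem}

\begin{proof}
By \eqref{eq2.2} with $u=U$, we must solve $\nab^*a\nab\rho+(1+\rho)(\nab^*b+w)=0$. Any $g$ with $\norm{g}_*<\infty$ satisfies $g=\nab^*(\nab G*g)$ and $\norm{\nab G*g}_q\le C\norm{g}_*$. Using \eqref{eq2.1}, we can therefore write the equation as $-\Delta\rho=\nab^*F(\rho)$, where
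\[
F(\rho):=(1-a)\nab\rho-(1+\rho)b+\nab G*\Bigl(\sum_jb_j(\cdot-e_j)\nab_j^*\rho-(1+\rho)w\Bigr).
\]
Consider the Banach space with norm $\norm{\rho}_{q^*}+\norm{\nab\rho}_q$, which dominates $\norm{\rho}_\infty$. We have $\norm{1-a}_\infty\le C\delta$. By \eqref{eq2.4} and \eqref{eq2.7}, the map $\rho\mapsto\cT F(\rho)$ is affine on this space, and both its constant term and its linear part have norm at most $C\delta$. For small $\delta_0$ it is a contraction, and its fixed point is the required $\rho$.
\end{proof}

\section{Renormalized multi-modes representation and its finite modes approximations}\label{sec-3}

This section has two aims. The first is to construct all modes of the problem with a constant envelope $\lambda$. The second is to estimate the residual when finitely many modes are kept and $\lambda$ is replaced by $v(x)$. In this section and the next, $d\ge5$ and the $\eta(x)$ are i.i.d.\ and centered, with finite moments of all orders.

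We look for formal power series
\begin{equation}\label{eq3.1}
u=\sum_{n\ge0}\lambda^nu_n,\qquad P(\lambda)=\sum_{n\ge1}c_n\lambda^n
\end{equation}
such that $(-\Delta+\lambda\eta+P(\lambda))u=0$ and $\E u=1$. Convergence of these series is never needed. Comparing powers of $\lambda$, we take $u_0\equiv1$ and, for $n\ge1$,
\begin{align}
-\Delta u_n&=S_n:=-\eta u_{n-1}-\sum_{j=1}^nc_ju_{n-j},\qquad \E u_n=0,\label{eq3.2}\\
c_n&:=-\E\bigl(\eta(0)u_{n-1}(0)\bigr).\label{eq3.3}
\end{align}
The choice \eqref{eq3.3} makes $\E S_n=0$. Note that $c_1=0$.

To justify the recursion we introduce some spaces of random fields. Let $\cS$ consist of the fields $f(x)=F(\eta(x+\cdot))$ with $F\in L^p$ for all $p<\infty$. Put $s=2d/(d+2)$, so that $s^*=2$, and define
\[
\cB:=\bigcap_{p<\infty}\ell^\infty(L^p),\qquad X:=\bigcap_{p<\infty}\ell^2(L^p),\qquad Y:=\bigcap_{p<\infty}\ell^s(L^p).
\]
Then $\cS\subset\cB$ and $Y\subset X\subset\cB$. By H\"older's inequality, $\cS$ and $\cB$ are algebras, and multiplication by an element of $\cB$ preserves $X$ and $Y$. We record two facts:
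\begin{equation}\label{eq3.4}
\nab G\in Y^d,\qquad Y\subset\nab^*(X^d).
\end{equation}
The first holds because $s(d-1)>d$, which is exactly the condition $d\ge5$. The second follows from $f=\nab^*(\nab G*f)$ and \eqref{eq2.3}.

For $f\in\cS$, let $f^\circ$ be the field obtained when $\eta(0)$ is replaced by an independent copy, and put $Df:=f^\circ-f$. Then
\begin{equation}\label{eq3.5}
\norm{f(0)-\E f(0)}_{L^p}\le C_p\norm{Df}_{2,p},\qquad 2\le p<\infty .
\end{equation}
Indeed, reveal the variables $\eta(y)$ one at a time. By Jensen's inequality and stationarity, the martingale difference of $f(0)$ at the site $y$ has $L^p$ norm at most $\norm{Df(-y)}_{L^p}$. Now \eqref{eq3.5} follows from Burkholder's square function inequality \cite{Bur} and the triangle inequality in $L^{p/2}$.

\begin{lemma}\label{lem3.1}
Let $g\in\cS$ and $\E g=0$.

{\rm(i)} If $Dg=-\Delta\varphi$ with $\varphi\in X$, then there is a unique $f\in\cS$ with $\E f=0$ and $-\Delta f=g$. It satisfies $Df=\varphi$.

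{\rm(ii)} If $Dg=\nab^*\Phi$ with $\Phi\in X^d$, then $g=\nab^*\sigma$ for some $\sigma\in\cS^d$.
\end{lemma}

\begin{proof}
Let $G_\mu$ be the kernel of $(\mu-\Delta)^{-1}$. Then $\mu G_\mu$ is a probability kernel and $\norm{\mu G_\mu}_2^2\le\mu G(0)$. Approximation by finitely supported fields shows that
\begin{equation}\label{eq3.6}
\norm{\mu G_\mu*\xi}_{2,p}\to0\quad\mbox{as }\mu\downarrow0,\qquad \xi\in X .
\end{equation}

(i) The centered field $f_\mu:=G_\mu*g\in\cS$ satisfies $Df_\mu=\varphi-\mu G_\mu*\varphi$. By \eqref{eq3.5} and \eqref{eq3.6}, $f_\mu(0)$ is Cauchy in every $L^p$. The limit field $f\in\cS$ is centered and $Df=\varphi$. Letting $\mu\downarrow0$ in $-\Delta f_\mu=g-\mu f_\mu$ gives $-\Delta f=g$. If $f\in\cS$ is centered and harmonic, then $\E|\nab f|^2=-\E(f\Delta f)=0$ by stationarity. So $f$ is shift invariant, and it vanishes by ergodicity.

(ii) The centered field $\sigma_\mu:=\nab G_\mu*g$ satisfies $D\sigma_\mu=\nab\cT\Phi-\mu G_\mu*\nab\cT\Phi$, as one sees by comparing Fourier symbols. By \eqref{eq2.4}, $\nab\cT\Phi\in X^d$. Hence $\sigma_\mu$ converges to some $\sigma\in\cS^d$ as in (i). Moreover $\nab^*\sigma_\mu=g-\mu G_\mu*g$. Since $Dg\in X$, the last term tends to zero in $L^p$ by \eqref{eq3.5} and \eqref{eq3.6}.
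\end{proof}

We can now construct the mode functions.

\begin{theorem}\label{thm3.2}
The recursion \eqref{eq3.2}--\eqref{eq3.3} has a unique solution $\{u_n\}\subset\cS$. Moreover, there are $\psi_n\in X$ with $\nab\psi_n\in Y^d$ such that, as formal power series,
\begin{equation}\label{eq3.7}
u^\circ=(1+\psi)u,\qquad \psi=\sum_{n\ge1}\lambda^n\psi_n .
\end{equation}
\end{theorem}

\begin{proof}
Let $n\ge1$. Assume that $u_0,\dots,u_{n-1}\in\cS$ have been constructed and that $Du_j\in X$ for $j<n$. For $n=1$ this is trivial. Then $c_1,\dots,c_n$ and $S_n$ are defined. Put
\[
\bar u=\sum_{j<n}\lambda^ju_j,\qquad Q=\lambda\eta+\sum_{j\le n}c_j\lambda^j,\qquad a_i(x)=\bar u(x)\bar u(x+e_i).
\]
Then $(-\Delta+Q)\bar u\equiv0$ modulo $\lambda^n$, and $a=1+\sum_{k\ge1}\lambda^ka^{(k)}$ with $a^{(k)}\in\cS^d$. The field $D\eta$ is supported at the origin.

We first find $\bar\psi=\sum_{j=1}^n\lambda^j\psi_j$ such that
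\begin{equation}\label{eq3.8}
\nab^*a\nab\bar\psi\equiv-\lambda\,(D\eta)\,\bar u\,\bar u^\circ\pmod{\lambda^{n+1}}.
\end{equation}
The coefficient of $\lambda^j$ on the right is supported at the origin. It thus equals $\beta_j\nab^*\nab G$ for a random variable $\beta_j$ with all moments finite. So \eqref{eq3.8} asks that
\[
-\Delta\psi_j=\nab^*F_j,\qquad F_j:=\beta_j\nab G-\sum_{k=1}^{j-1}a^{(k)}\nab\psi_{j-k},\qquad 1\le j\le n.
\]
We define $\psi_j:=\cT F_j$ successively. If $\nab\psi_1,\dots,\nab\psi_{j-1}\in Y^d$, then $F_j\in Y^d$ by \eqref{eq3.4}. Then \eqref{eq2.4} with $t=s$ gives $\psi_j\in X$ and $\nab\psi_j\in Y^d$. The field $\psi_j$ involves only $u_0,\dots,u_{j-1}$, so it does not depend on $n$.

Next we apply \eqref{eq2.2} to $\bar u$ and $\bar\psi$. Since $\bar\psi$ has no constant term, the last term of \eqref{eq2.2} vanishes modulo $\lambda^{n+1}$. At each site $\bar u$ is an invertible power series. Dividing by it, we obtain from \eqref{eq3.8}
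\[
(-\Delta+Q)(\bar u\bar\psi)\equiv-\lambda\,(D\eta)\,\bar u^\circ\pmod{\lambda^{n+1}}.
\]
The coefficients $\varphi_j$ of $\bar u\bar\psi$ belong to $X$, with $\varphi_0=0$. For $1\le j\le n$ they satisfy
\begin{equation}\label{eq3.9}
-\Delta\varphi_j=-\eta\varphi_{j-1}-\sum_{k=1}^jc_k\varphi_{j-k}-(D\eta)u^\circ_{j-1}.
\end{equation}
On the other hand, the definition of $S_j$ gives
\begin{equation}\label{eq3.10}
DS_j=-\eta Du_{j-1}-\sum_{k=1}^jc_kDu_{j-k}-(D\eta)u^\circ_{j-1}.
\end{equation}
For $j<n$ we have $DS_j=-\Delta Du_j$. A harmonic element of $X$ is almost surely in $\ell^2$, hence zero. Comparing \eqref{eq3.9} with \eqref{eq3.10} for $j=1,\dots,n-1$ in turn, we find $\varphi_j=Du_j$. The same comparison for $j=n$ gives $DS_n=-\Delta\varphi_n$.

Lemma \ref{lem3.1}(i) now provides a unique $u_n\in\cS$ solving \eqref{eq3.2}, and $Du_n=\varphi_n\in X$. This closes the induction. The identities $Du_n=\varphi_n$, $n\ge0$, are \eqref{eq3.7}.
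\end{proof}

When $\lambda$ is allowed to vary in space, an error appears that is linear in $\nab\lambda$. The next lemma shows that its coefficient is a divergence. A dot denotes the derivative in $\lambda$.

\begin{lemma}\label{lem3.3}
For $1\le i\le d$ define $J_{i,n}\in\cS$ by
\[
J_i(x)=\sum_{n\ge0}\lambda^nJ_{i,n}(x):=u(x)\bigl(\dot u(x+e_i)-\dot u(x-e_i)\bigr).
\]
Then $J_{i,n}=\nab^*\sigma_{i,n}$ for some $\sigma_{i,n}\in\cS^d$.
\end{lemma}

\begin{proof}
By uniqueness, replacing $\eta(x)$ by $\eta(-x)$ replaces each $u_n(x)$ by $u_n(-x)$. This preserves the law of $\eta$ and changes the sign of $J_{i,n}(0)$. Hence $\E J_{i,n}=0$.

Let $X_1:=\{\xi\in X;\ \nab\xi\in Y^d\}$. This class is closed under products and contains every $\psi_n$. By \eqref{eq2.1} and \eqref{eq3.4},
\begin{equation}\label{eq3.11}
\xi\,\nab^*\sigma\in\nab^*(X^d)\qquad\forall\xi\in X_1,\ \sigma\in\cS^d .
\end{equation}
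From \eqref{eq3.7} we have $\dot u^\circ=(1+\psi)\dot u+\dot\psi u$. Insert this and \eqref{eq3.7} into $J_i^\circ(x)$. Then replace $\psi(x\pm e_i)$ and $\dot\psi(x\pm e_i)$ by their values at $x$, which changes each coefficient by an element of $Y$. With $a_i(x)=u(x)u(x+e_i)$ we have $u(x)(u(x+e_i)-u(x-e_i))=-\nab_i^*a_i(x)$. Therefore
\[
DJ_i=(2\psi+\psi^2)J_i-(1+\psi)\dot\psi\,\nab_i^*a_i+R_i,
\]
where all coefficients of $R_i$ lie in $Y$.

The coefficients of $2\psi+\psi^2$ and of $(1+\psi)\dot\psi$ lie in $X_1$. The first of these series has no constant term, so the coefficient of $\lambda^n$ on the right involves $J_{i,k}$ only for $k<n$. If the lemma holds for those $k$, then $DJ_{i,n}\in\nab^*(X^d)$ by \eqref{eq3.11} and \eqref{eq3.4}. Lemma \ref{lem3.1}(ii) then gives the assertion for $n$. Induction on $n\ge0$ finishes the argument.
\end{proof}

We turn to a variable envelope $v=\veps h$ with $0<\veps\le1$.

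\begin{definition}\label{def3.4}
Let $N\ge1$. A function $h:\Z^d\to\R$ is called $N$-admissible if, for some $q\in(2,d)$,
\[
\norm{\nab h}_q+\norm{\nab^2h}_*+\norm{h^{N+1}}_*<\infty .
\]
\end{definition}

Such an $h$ lies in $\ell^{(N+1)q}$, so it is bounded. By \eqref{eq2.7}, the function
\[
m(x):=\sum_{|y-x|\le1}\bigl(|h|^{N+1}+|\nab h|^2+|\nab^2h|\bigr)(y)
\]
satisfies $\norm{m}_*<\infty$. We define the counterterm, the operator and the finite modes approximation by
\begin{equation}\label{eq3.12}
P_N(\lambda):=\sum_{n=1}^Nc_n\lambda^n,\quad H:=-\Delta+v\eta+P_N(v),\quad U(x):=\sum_{n=0}^Nv(x)^nu_n(x).
\end{equation}

\begin{theorem}\label{thm3.5}
Let $h$ be $N$-admissible. Then $U\,HU=\nab^*b+w$, where for all $x\in\Z^d$ and $p<\infty$
\begin{equation}\label{eq3.13}
\norm{b(x)}_{L^p}\le C_p\,\veps|\nab h(x)|,\qquad \norm{w(x)}_{L^p}\le C_p\,\veps\,m(x).
\end{equation}
\end{theorem}

\begin{proof}
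Write $f\simeq g$ if $\norm{f(x)-g(x)}_{L^p}\le C_p\veps m(x)$ for all $x$ and $p$. Put $\bar u(y;\lambda):=\sum_{n\le N}\lambda^nu_n(y)$. Then
\begin{align*}
HU(x)&=\bigl[(-\Delta+\lambda\eta+P_N(\lambda))\bar u(\cdot\,;\lambda)\bigr](x)\Big|_{\lambda=v(x)}\\
&\qquad-\sum_{y\sim x}\bigl(\bar u(y;v(y))-\bar u(y;v(x))\bigr).
\end{align*}
By \eqref{eq3.2}, the expression in square brackets is a polynomial in $\lambda$ that is divisible by $\lambda^{N+1}$ and has coefficients in $\cS$. So the first term is $\simeq0$. In the sum we expand to first order in $v(y)-v(x)$. The quadratic remainder is $\simeq0$. Moreover,
\[
v(x+e_i)-v(x)=\nab_iv(x),\qquad v(x-e_i)-v(x)=-\nab_iv(x)+\nab_i\nab_iv(x-e_i).
\]
Since $U$ is bounded in every $L^p$, uniformly in $x$ and $\veps$, we get
\[
U\,HU(x)\simeq-\sum_i\nab_iv(x)\,\bar u(x;\lambda)\bigl(\partial_\lambda\bar u(x+e_i;\lambda)-\partial_\lambda\bar u(x-e_i;\lambda)\bigr)\Big|_{\lambda=v(x)} .
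\]
The polynomial that multiplies $\nab_iv(x)$ agrees with $J_i(x)$ modulo $\lambda^N$. Also $|\nab_ih(x)|\le|h(x)|+|h(x+e_i)|$, so $|\nab_ih|\,|h|^N\le Cm$ by Young's inequality. Lemma \ref{lem3.3} therefore gives
\[
U\,HU\simeq-\sum_i\sum_{n<N}f_{i,n}\nab^*\sigma_{i,n},\qquad f_{i,n}:=v^n\nab_iv .
\]
Finally, $|\nab_j^*f_{i,n}|\le C\veps m$. By \eqref{eq2.1}, $U\,HU\simeq\nab^*b$ with $b:=-\sum_i\sum_{n<N}f_{i,n}\sigma_{i,n}$. This field satisfies the first bound in \eqref{eq3.13}.
\end{proof}

\section{Extended states for power law envelopes}\label{sec-4}

We now combine the stability estimate of Section \ref{sec-2} with the residual estimate of Section \ref{sec-3}. We first check that the envelope \eqref{eq1.3} is covered, in spite of the corners of the maximum norm.

\begin{lemma}\label{lem4.1}
If $\alpha>0$, $N\ge1$ and $(N+1)\alpha>2$, then $h(x)=|x|^{-\alpha}$ is $N$-admissible. The same is true with the Euclidean norm in place of the maximum norm.
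\end{lemma}

\begin{proof}
Let $\beta:=\min\{1,\alpha,(N+1)\alpha-2\}$ and fix $q\in(d/(1+\beta),d)$. Then $q>2$. Let $\Gamma$ be the set of $x$ such that $|x_i|$ and $|x_j|$ differ by at most $4$ for some $i\ne j$. For either norm,
\[
|\nab h|\le C|x|^{-1-\beta},\qquad h^{N+1}+|\nab^2h|\le g:=C|x|^{-2-\beta}+C|x|^{-1-\beta}\mathbf 1_\Gamma .
\]
In particular $\nab h\in\ell^q$. A cube of radius $r\ge1$ contains at most $Cr^{d-1}$ points of $\Gamma$. Hence the sum of $g$ over $r\le|y|\le2r$ is at most $Cr^{d-2-\beta}$. For $r\le|x|/2$, its sum over $|y-x|\le r$ is at most $Cr^{d-1}|x|^{-1-\beta}$. Summing over dyadic shells, we find that the region $|y-x|>|x|/2$ contributes at most $C|x|^{-1-\beta}$ to $I*g(x)$. The remaining region contributes at most $C|x|^{-1-\beta}\log(e|x|)$. Thus $I*g\in\ell^q$.
\end{proof}

The following theorem contains Bourgain's conjecture.

\begin{theorem}\label{thm4.2}
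Let $d\ge5$, and let the $\eta(x)$ be i.i.d.\ and centered, with finite moments of all orders. Let $h$ be $N$-admissible; for instance, $h(x)=|x|^{-\alpha}$ with any $\alpha>0$ and any $N\ge1$ such that $(N+1)\alpha>2$. Set
\[
v=\veps h,\qquad W=\sum_{n=2}^Nc_nv^n,
\]
with $c_n$ given by \eqref{eq3.3}. Then there are $\veps_0,C>0$ and constants $C_p$ such that the following holds for all $0<\veps\le\veps_0$ and $p<\infty$. With probability at least $1-C_p\veps^p$, problem \eqref{eq1.1}--\eqref{eq1.2} has a solution $\zeta$ with $\zeta(x)\to1$ as $|x|\to\infty$. On the same event, $H\ge0$ and \eqref{eq2.6} holds.
\end{theorem}

\begin{proof}
Let $U$, $b$ and $w$ be as in Theorem \ref{thm3.5}, and put
\[
\Xi:=\norm{U-1}_{(N+1)q}+\norm{b}_q+\norm{w}_* .
\]
By \eqref{eq3.12}, $\norm{U(x)-1}_{L^p}\le C_p\veps|h(x)|$. For $p\ge(N+1)q$, Minkowski's inequality and \eqref{eq3.13} give
\[
\norm{\Xi}_{L^p}\le C_p\veps\bigl(\norm{h}_{(N+1)q}+\norm{\nab h}_q+\norm{m}_*\bigr).
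\]
By Markov's inequality, $\PP(\Xi>\sqrt\veps)\le C_p\veps^p$ for every $p$.

Suppose that $\Xi\le\sqrt\veps\le\delta_0$. Theorem \ref{thm2.2} yields a solution $\zeta=U(1+\rho)$ with $\norm{\zeta-1}_\infty\le C\sqrt\veps$. It tends to $1$ at infinity because $U-1\in\ell^{(N+1)q}$ and $\rho\in\ell^{q^*}$. If $C\sqrt{\veps_0}\le1/2$, the last assertion follows from Lemma \ref{lem2.1}.
\end{proof}

\begin{remark}
For $\eta=\pm1$ the recursion gives $c_n=0$ for odd $n$, $c_2=G(0)$ and $c_4=\sum_xG(x)^3-2G(0)^3$. These are the constants of Bourgain's fourth order renormalization, namely $\sigma$ and $-\rho$ in the notation of \cite[Section 4.1]{LSZ}.
\end{remark}

\section{Extended states for logarithmic envelopes}\label{sec-5}

If $v$ decays more slowly than every power, no finite number of modes leaves a short range residual. We therefore impose the summed form of \eqref{eq3.2}--\eqref{eq3.3}, namely $\E\zeta=1$ and $W=-\E(v\eta\zeta)$, on the solution itself. The expectations are weighted by a cutoff to the set where $\zeta$ is close to $1$, because on that set \eqref{eq2.2} again controls the effect of resampling.

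In this section $d\ge3$, and the $\eta(x)$ are independent and centered with $|\eta(x)|\le1$. They need not have the same law. Constants depend only on $d$. Put $L(x):=\log(e|x|)$ and $k(x,y):=|v(y)|\,|x-y|^{2-d}$, and define
\begin{equation}\label{eq5.1}
\Theta(x):=\sum_{|y-x|^d\le L(x)}k(x,y)+\Bigl(L(x)\sum_{|y-x|^d>L(x)}k(x,y)^2\Bigr)^{1/2}.
\end{equation}
We assume that $\sup_x\Theta(x)\le\theta$, where $0<\theta\le\theta_0$ and $\theta_0=\theta_0(d)$ is small. In particular,
\begin{equation}\label{eq5.2}
|v(x)|\le\theta,\qquad \sum_yk(x,y)^2\le\theta^2\qquad\forall x\in\Z^d.
\end{equation}

\subsection{The finite volume problem}\label{sec-5.1}
Fix a cube $\Lambda$. Let $\cO$ be the set of $Q\in\R^\Lambda$ for which there is a positive function $\zeta_Q$ with
\[
(-\Delta+Q)\zeta_Q=0\quad\mbox{in }\Lambda,\qquad \zeta_Q=1\quad\mbox{outside }\Lambda .
\]
For $Q\in\cO$, identity \eqref{eq2.2} shows that the Dirichlet operator $H_Q=-\Delta+Q$ on $\Lambda$ is positive definite. Hence $\zeta_Q$ is unique, $\cO$ is open, and $\zeta_Q$ depends continuously on $Q$. Put $M(Q):=\norm{\zeta_Q-1}_\infty$ on $\cO$ and $M:=\infty$ elsewhere. The set $\cG:=\{M\le1/2\}$ is the image of a compact set under $\zeta\mapsto\Delta\zeta/\zeta$, so it is compact. It follows that $\min\{M,1/2\}$ is continuous on all of $\R^\Lambda$.

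\begin{lemma}\label{lem5.1}
There is $C_1=C_1(d)$ such that for $Q,Q'\in\cG$ and $x\in\Lambda$
\begin{equation}\label{eq5.3}
|\zeta_Q(x)-\zeta_{Q'}(x)|\le d_x(Q,Q'):=C_1\sum_{y\in\Lambda}|x-y|^{2-d}|Q(y)-Q'(y)|.
\end{equation}
Moreover, if $M(Q)\le1/4$ and $Q'\in\R^\Lambda$ differs from $Q$ at one site by at most $2\theta$, then $Q'\in\cG$.
\end{lemma}

\begin{proof}
We have $H_Q(\zeta_Q-\zeta_{Q'})=(Q'-Q)\zeta_{Q'}$. By \eqref{eq2.2} and \eqref{eq2.5}, $0\le H_Q^{-1}(x,y)\le C|x-y|^{2-d}$. This gives \eqref{eq5.3}.

Suppose the second assertion fails. Then $\min\{M,1/2\}$ takes the value $1/2$ for a first time on the segment from $Q$ to $Q'$, say at $Q''$. Since $\cG$ is closed, $Q''\in\cG$. By \eqref{eq5.3}, $1/2\le1/4+2C_1\theta$, which is false for small $\theta_0$.
\end{proof}

We define the following continuous functions on $\R^\Lambda$:
\[
f:=\min\{M,1/4\},\qquad \chi:=1-4f,\qquad Z_x(Q):=\min_{Q'\in\cG}\bigl(\zeta_{Q'}(x)+d_x(Q,Q')\bigr).
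\]
Here $Z_x$, $x\in\Lambda$, is McShane's extension \cite{McS}. By \eqref{eq5.3}, it equals $\zeta_Q(x)$ on $\cG$, and it is $1$-Lipschitz for $d_x$ on $\R^\Lambda$. Where $\chi>0$ we have $3/4\le Z_x\le5/4$. From now on these functions are evaluated at
\[
Q=\tau v\eta+W,\qquad \tau\in[0,1],\quad W\in\R^\Lambda,
\]
and are regarded as functions of $\eta\in[-1,1]^\Lambda$.

We need two concentration inequalities for a function $F$ of independent variables \cite[Theorems 6.2 and 6.7]{BLM}. If changing $\eta(y)$ changes $F$ by at most $b_y$, then
\begin{equation}\label{eq5.4}
\PP(|F-\E F|>t)\le2\exp\Bigl(-2t^2\big/\sum_yb_y^2\Bigr).
\end{equation}
If $\sum_y(F-\inf_{\eta(y)}F)^2\le B$ everywhere, then
\begin{equation}\label{eq5.5}
\PP(F-\E F>t)\le\exp\bigl(-t^2/(2B)\bigr).
\end{equation}

\begin{lemma}\label{lem5.2}
Suppose that $(\tau,W)$ satisfies
\begin{equation}\label{eq5.6}
\E\chi\ge1/2,\qquad \E(\chi Z_x)=\E\chi\quad\forall x\in\Lambda .
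\end{equation}
Then, with probability at least $1-e^{-c/\theta}$,
\begin{equation}\label{eq5.7}
Q\in\cO\quad\mbox{and}\quad|\zeta_Q(x)-1|\le\theta^{-1/2}\Theta(x)\quad\forall x\in\Z^d .
\end{equation}
Furthermore, $\E\chi>1/2$.
\end{lemma}

\begin{proof}
We first study $f$. Suppose that $f(Q)$ can be lowered by changing one coordinate of $\eta$. The modified potential has $M<1/4$, so $Q\in\cG$ by Lemma \ref{lem5.1}. Choose $x\in\Lambda$ with $|\zeta_Q(x)-1|=M(Q)$. Let $y$ be any site, and let $Q'$ be obtained by a change of $\eta(y)$ with $f(Q')<f(Q)$. Then $Q'\in\cG$ and
\begin{equation}\label{eq5.8}
f(Q)-f(Q')\le M(Q)-M(Q')\le|\zeta_Q(x)-\zeta_{Q'}(x)|\le2C_1k(x,y).
\end{equation}
The point $x$ does not depend on $y$. By \eqref{eq5.2}, inequality \eqref{eq5.5} applies to $f$ with $B=4C_1^2\theta^2$. Since $\E f\le1/8$ by \eqref{eq5.6}, we obtain
\begin{equation}\label{eq5.9}
\PP(Q\notin\cG)\le\PP(f=1/4)\le e^{-c/\theta^2}.
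\end{equation}

Next we study $Z_x$. Changing $\eta(y)$ changes $Z_x$ by at most $2C_1k(x,y)$. Setting $\eta(y)=0$ for all $y$ with $|y-x|^d\le L(x)$ changes it by at most $C_1\Theta(x)$. To the resulting function we apply \eqref{eq5.4}, with $\sum_yb_y^2\le4C_1^2\Theta(x)^2/L(x)$. This gives, for $t>0$,
\begin{equation}\label{eq5.10}
\PP\bigl(|Z_x-\E Z_x|>(2C_1+t)\Theta(x)\bigr)\le2e^{-ct^2L(x)}.
\end{equation}
In particular $\E|Z_x-\E Z_x|\le C\Theta(x)$. By \eqref{eq5.6}, $(1-\E Z_x)\E\chi=\E(\chi(Z_x-\E Z_x))$. Hence $|\E Z_x-1|\le C\Theta(x)$. Now take $t=\theta^{-1/2}/2$ in \eqref{eq5.10}. For small $\theta_0$,
\[
\sum_{x\in\Lambda}\PP\bigl(|Z_x-1|>\theta^{-1/2}\Theta(x)\bigr)\le2\sum_{x\in\Z^d}(e|x|)^{-c/\theta}\le Ce^{-c/\theta}.
\]
Together with \eqref{eq5.9}, this proves the first assertion, after decreasing $c$ and $\theta_0$. On the event \eqref{eq5.7} we have $M\le\sqrt\theta$. Thus $\E\chi\ge(1-4\sqrt\theta)(1-e^{-c/\theta})>1/2$.
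\end{proof}

\subsection{The counterterm and the infinite volume limit}\label{sec-5.2}
The last assertion of Lemma \ref{lem5.2} strictly improves its first hypothesis. This permits a continuation argument in $\tau$.

\begin{lemma}\label{lem5.3}
There is $W\in\R^\Lambda$ with $|W|\le Cv^2$ such that $(1,W)$ satisfies \eqref{eq5.6}.
\end{lemma}

\begin{proof}
The set $\cD:=\{(\tau,W);\ \E\chi>1/2\}$ is relatively open in $[0,1]\times\R^\Lambda$. It is bounded because $\cG$ is. On its closure define the continuous map
\[
T_\tau(W)(x):=-\tau v(x)\,\frac{\E(\eta(x)\chi Z_x)}{\E(\chi Z_x)},\qquad x\in\Lambda .
\]
The denominator is at least $3/8$.

Suppose that $T_\tau(W)=W$. Consider $g(x):=\E(\chi\zeta_Q(x))$, where the integrand is zero if $\chi=0$. In $\Lambda$,
\[
\Delta g=\E\bigl(\chi\,(\tau v\eta+W)\,\zeta_Q\bigr)=0,
\]
and $g=\E\chi$ outside $\Lambda$. Hence $g\equiv\E\chi$, and \eqref{eq5.6} holds. By Lemma \ref{lem5.2}, $(\tau,W)\in\cD$. So there is no fixed point on the relative boundary of $\cD$.

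By homotopy invariance (cf.\ \cite{LS}), the Brouwer degree at $0$ of $W\mapsto W-T_\tau(W)$ on the slice $\{W;\ (\tau,W)\in\cD\}$ does not depend on $\tau$. Since $T_0=0$ and $(0,0)\in\cD$, this degree is $1$. Therefore $T_1$ has a fixed point $W$, and it satisfies \eqref{eq5.6}.

It remains to bound $W$. By \eqref{eq5.8}, changing $\eta(y)$ changes $\chi$ by at most $8C_1|v(y)|$. It changes $Z_y$ by at most $2C_1|v(y)|$. Since $|Z_y|\le5/4$ where $\chi>0$, the product $\chi Z_y$ changes by at most $C|v(y)|$. Its value at $\eta(y)=0$ is independent of the centered variable $\eta(y)$. Subtracting this value, we get $|\E(\eta(y)\chi Z_y)|\le C|v(y)|$, and so $|W(y)|\le Cv(y)^2$.
\end{proof}

\begin{theorem}\label{thm5.4}
Let $d\ge3$ and $\sup_x\Theta(x)\le\theta\le\theta_0$. Then there is a deterministic $W:\Z^d\to\R$ with $|W|\le Cv^2$ such that, with probability at least $1-e^{-c/\theta}$, equation \eqref{eq1.1} has a solution satisfying $|\zeta-1|\le\theta^{-1/2}\Theta$ in $\Z^d$.
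\end{theorem}

\begin{proof}
Take cubes $\Lambda_j\uparrow\Z^d$. Let $W_j$ be given by Lemma \ref{lem5.3}, and let $E_j$ be the corresponding event \eqref{eq5.7}. After passing to a subsequence, $W_j$ converges pointwise to some $W$ with $|W|\le Cv^2$. The event that infinitely many $E_j$ occur has probability at least $1-e^{-c/\theta}$. On this event, a further subsequence of the finite volume solutions, which may depend on $\eta$, converges pointwise. Its limit solves \eqref{eq1.1} and obeys the stated bound.
\end{proof}

Specializing to $d\ge5$, we arrive at the second main result. It requires no regularity of the envelope.

\begin{theorem}\label{thm5.5}
Let $d\ge5$, and let the $\eta(x)$ be independent and centered with $|\eta(x)|\le1$. There are $\veps_0,c,C>0$, depending only on $d$, with the following property. If $0<\veps\le\veps_0$ and
\begin{equation}\label{eq5.11}
|v(x)|\le\veps\,\bigl(\log(e|x|)\bigr)^{-2/d}\qquad\forall x\in\Z^d,
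\end{equation}
then there is a deterministic $W$ with $|W|\le Cv^2$ such that, with probability at least $1-e^{-c/\veps}$, problem \eqref{eq1.1}--\eqref{eq1.2} has a solution, $H\ge0$, and \eqref{eq2.6} holds. If in addition $v(x)=o((\log|x|)^{-2/d})$, then $\zeta(x)\to1$ at infinity.
\end{theorem}

\begin{proof}
Since $d\ge5$,
\[
\sum_{|z|^d\le L}|z|^{2-d}\le CL^{2/d},\qquad L\sum_{|z|^d>L}|z|^{4-2d}\le CL^{4/d}\qquad(L\ge1).
\]
We use these bounds for the terms of \eqref{eq5.1} with $|y|\ge|x|/2$, for which $L(y)\ge cL(x)$. There are at most $C|x|^d$ other terms, and they have $|x-y|\ge|x|/2$. They enter the first sum in \eqref{eq5.1} only for $|x|\le C$. Consequently,
\[
\Theta(x)\le C\sup_{|y|\ge|x|/2}|v(y)|L(y)^{2/d}+C\norm{v}_\infty\bigl(L(x)|x|^{4-d}\bigr)^{1/2}.
\]
Thus $\Theta\le C\veps$, and $\Theta(x)\to0$ under the additional assumption. Apply Theorem \ref{thm5.4} with $\theta=C\veps$, and then Lemma \ref{lem2.1}.
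\end{proof}

\section{Optimality of the decay rate and of the counterterm}\label{sec-6}

In this last section we show that the rate in \eqref{eq5.11} cannot be improved by any choice of $W$. To eliminate $W$ we compare two samples, using the following lemma.

\begin{lemma}\label{lem6.1}
Suppose that $(-\Delta+Q)\zeta=0$ and $(-\Delta+Q')\zeta'=0$ in $\Z^d$, with $1\le\zeta\le A$ and $\zeta'>0$. If $Q-Q'\ge t>0$ on a cube of integer radius $r\ge1$, then $tr^2\le CA^2$, where $C=C(d)$.
\end{lemma}

\begin{proof}
By \eqref{eq2.2} with $u=\zeta'$, the quadratic form of $-\Delta+Q'$ is nonnegative on finitely supported functions. Let $z$ be the center of the cube, and put $\phi(x):=(1-r^{-1}\max_i|x_i-z_i|)_+$. By \eqref{eq2.2} with $u=\zeta$,
\begin{align*}
0\le\bigl(\zeta\phi,(-\Delta+Q')\zeta\phi\bigr)&=\sum_{x,i}a_i|\nab_i\phi|^2-\sum_x(Q-Q')\zeta^2\phi^2\\
&\le CA^2r^{d-2}-c\,t\,r^d ,
\end{align*}
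which is the assertion.
\end{proof}

\begin{theorem}\label{thm6.2}
Let $d\ge3$, and let the $\eta(x)$ be i.i.d.\ and not almost surely constant. There is $c_*>0$, depending only on $d$ and the law of $\eta$, with the following property. Suppose that $|v(x)|\ge K(\log(e|x|))^{-2/d}$ for all large $|x|$. Then, for every deterministic $W:\Z^d\to\R$, almost surely every positive solution of \eqref{eq1.1} satisfies
\[
\sup\zeta\ge c_*\sqrt K\,\inf\zeta .
\]
In particular, if $|v(x)|(\log|x|)^{2/d}\to\infty$, then almost surely \eqref{eq1.1} has no solution bounded between two positive constants.
\end{theorem}

\begin{proof}
Let $E_A$ be the set of $\eta$ for which \eqref{eq1.1} has a solution with $1\le\zeta\le A$. By compactness of $[1,A]^{\Z^d}$, it is closed in the product topology. It suffices to show that $\PP(E_A)>0$ implies $A\ge c_*\sqrt K$.

Let $\eta'$ be an independent copy of $\eta$. Choose $t_0>0$ and $p_0\in(0,1)$ with $\PP(\eta(0)-\eta'(0)\ge t_0)\ge p_0$. For a large integer $R$ put
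\[
r:=\lfloor\gamma(\log R)^{1/d}\rfloor,\qquad\mbox{where}\quad(3\gamma)^d\log(1/p_0)=1 .
\]
Call a cube of radius $r$ good if $v(\eta-\eta')\ge t_0|v|$ at all its sites. Since $\eta-\eta'$ is symmetric, a given cube is good with probability at least $p_0^{(3r)^d}\ge1/R$. For large $R$, the shell $R\le|x|\le2R$ contains $R^2$ disjoint cubes of radius $r$. The probability that none of them is good is at most $e^{-R}$.

If $\PP(E_A)>0$ and $R$ is large, then with positive probability $\eta\in E_A$, $\eta'\in E_A$, and one of these cubes is good. Apply Lemma \ref{lem6.1} with $Q=v\eta+W$ and $Q'=v\eta'+W$. It gives
\[
t_0K\bigl(\log(2eR)\bigr)^{-2/d}r^2\le CA^2 .
\]
Letting $R\to\infty$, we obtain $t_0\gamma^2K\le CA^2$, as required.
\end{proof}

\begin{remark}
Let $d\ge5$, $\eta=\pm1$ and $v(x)=\veps(\log(e|x|))^{-\beta}$ with $\veps$ small. By Theorems \ref{thm5.5} and \ref{thm6.2}, some deterministic $W$ makes \eqref{eq1.1}--\eqref{eq1.2} solvable with positive probability if and only if $\beta\ge2/d$.
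\end{remark}

\begin{remark}
For $v=\veps|x|^{-\alpha}$, the coefficients $c_n$ with $n\alpha<2$ in Theorem \ref{thm4.2} are forced. Let $\widetilde P$ be a real polynomial whose first coefficient different from that of $P_N$ has index $n<2/\alpha$. For large $R$, the function $\widetilde P(v)-P_N(v)$ has one sign and modulus at least $c\veps^nR^{-n\alpha}$ on the cube of radius $R$ centered at $3Re_1$. Since $R^{2-n\alpha}\to\infty$, Lemma \ref{lem6.1} shows that, for a given $\eta$, the counterterms $P_N(v)$ and $\widetilde P(v)$ cannot both yield a solution bounded between two positive constants.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCP} A. Benedek, A. P. Calder\'on and R. Panzone.
\newblock Convolution operators on Banach space valued functions.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 48:356--365, 1962.

\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou.
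\newblock {\em Asymptotic Analysis for Periodic Structures}.
\newblock North-Holland, Amsterdam, 1978.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart.
\newblock {\em Concentration Inequalities: A Nonasymptotic Theory of Independence}.
\newblock Oxford University Press, 2013.

\bibitem{Bou02} J. Bourgain.
\newblock On random Schr\"odinger operators on $\Z^2$.
\newblock {\em Discrete Contin. Dyn. Syst.}, 8:1--15, 2002.

\bibitem{Bou03} J. Bourgain.
\newblock Random lattice Schr\"odinger operators with decaying potential: some higher dimensional phenomena.
\newblock In {\em Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807, pp. 70--98, Springer, 2003.

\bibitem{Bou08} J. Bourgain.
\newblock On the absence of dynamical localization in higher dimensional random Schr\"odinger operators.
\newblock In {\em Perspectives in Partial Differential Equations, Harmonic Analysis and Applications}, Proc. Sympos. Pure Math. 79, Amer. Math. Soc., 2008.

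\bibitem{Bou18} J. Bourgain.
\newblock On a homogenization problem.
\newblock {\em J. Stat. Phys.}, 172:314--320, 2018.

\bibitem{Bur} D. L. Burkholder.
\newblock Distribution function inequalities for martingales.
\newblock {\em Ann. Probab.}, 1:19--42, 1973.

\bibitem{Del} T. Delmotte.
\newblock Parabolic Harnack inequality and estimates of Markov chains on graphs.
\newblock {\em Rev. Mat. Iberoamericana}, 15:181--232, 1999.

\bibitem{Elg} A. Elgart.
\newblock Lifshitz tails and localization in the three-dimensional Anderson model.
\newblock {\em Duke Math. J.}, 146:331--360, 2009.

\bibitem{FLL} X. Feng, J. Lin and C. Lorton.
\newblock An efficient numerical method for acoustic wave scattering in random media.
\newblock arXiv:1402.5407, 2014.

\bibitem{GO} A. Gloria and F. Otto.
\newblock An optimal variance estimate in stochastic homogenization of discrete elliptic equations.
\newblock {\em Ann. Probab.}, 39:779--856, 2011.

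\bibitem{KLS} A. Kiselev, Y. Last and B. Simon.
\newblock Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators.
\newblock {\em Comm. Math. Phys.}, 194:1--45, 1998.

\bibitem{LS} J. Leray and J. Schauder.
\newblock Topologie et \'equations fonctionnelles.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 51:45--78, 1934.

\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis.
\newblock A diagram-free approach to the stochastic estimates in regularity structures.
\newblock {\em Invent. Math.}, 237:1469--1565, 2024.

\bibitem{LSZ} S. Liu, Y. Shi and Z. Zhang.
\newblock Extended states for the random Schr\"odinger operator on $\Z^d$ ($d\ge5$) with decaying Bernoulli potential.
\newblock arXiv:2505.04077, 2025.

\bibitem{McS} E. J. McShane.
\newblock Extension of range of functions.
\newblock {\em Bull. Amer. Math. Soc.}, 40:837--842, 1934.

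\bibitem{SW} E. M. Stein and S. Wainger.
\newblock Discrete analogues in harmonic analysis II: fractional integration.
\newblock {\em J. Anal. Math.}, 80:335--355, 2000.

\bibitem{Uch} K. Uchiyama.
\newblock Green's functions for random walks on $\Z^N$.
\newblock {\em Proc. London Math. Soc.}, 77:215--240, 1998.

\end{thebibliography}
\end{document}
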